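\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bR}{{\mathbb R}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bH}{{\mathbb H}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bV}{{\mathbb V}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}
\baselineskip13pt

\title{Compact Lie groups act freely on products of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a compact Lie group with a faithful unitary representation of fixity $f$. We show that $G$ acts freely and smoothly on a product of $f+1$ spheres. It follows that every compact Lie group acts freely on some product of spheres, and we find the least number of spheres for the unitary and orthogonal groups. For finite groups, the result removes a restriction on the order of $G$ from a theorem of Adem, Davis and \"Unl\"u.
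\end{abstract}

\thanks{2020 {\it Mathematics Subject Classification.} Primary: 57S25; Secondary: 57S15, 57S17, 55R91, 57R67.}

\maketitle

\section{Introduction}

Unless we say otherwise, all groups are compact Lie groups, possibly finite, and all subgroups are closed. A \emph{product of spheres} is a manifold $S^{m_1}\times\dots\times S^{m_k}$ with its standard smooth structure, where each $m_i\geq 1$. Let $G$ be a nontrivial subgroup of $U(n)$ and let $V=\bC^n$. The \emph{fixity} of $G$ is the number
$$f=\max\{\dim_{\bC}V^g \mid 1\neq g\in G\}.$$
Thus $0\leq f<n$, and $f=0$ exactly when $G$ acts freely on the unit sphere $S(V)$. In general $G$ acts freely on the Stiefel manifold $U(n)/U(n-f-1)$. This manifold is an iterated bundle of $f+1$ spheres, but it is rarely a product. We show that it can always be replaced by one.

\begin{theorem}\label{thm:intro1}
Let $G$ be a subgroup of $U(n)$ with fixity $f$. Then $G$ acts freely and smoothly on a product of $f+1$ spheres, with trivial action on integral homology.
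\end{theorem}

We prove Theorem \ref{thm:intro1} in Section \ref{sect:Proof}. The main step, carried out in Section \ref{sect:Fibrations}, is the construction of a tower of $Sp(n)$-equivariant spherical fibrations. These fibrations are trivial once the action is forgotten, and each one removes the largest remaining isotropy group. We then use surgery to replace the singular set of $G$ by a manifold, and obtain the last sphere by thickening.

For finite groups, the problem of turning the action on the Stiefel manifold into an action on a product goes back to Adem, Davis and \"Unl\"u \cite{ADU}. They obtained smooth free actions on $f+1$ spheres when $f\leq 2$, and also when $f\leq n-2$ and $|G|$ is prime to $(n-1)!$. \"Unl\"u and Yal\c c\i n \cite{UY} showed that every finite group of fixity $f$ acts freely on a finite complex homotopy equivalent to a product of $f+1$ spheres. The usual thickening of such a complex gives a smooth action, but on $f+2$ spheres. Theorem \ref{thm:intro1} gives the smooth statement with $f+1$ spheres for all finite groups.

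For groups of positive dimension the existence of any free action on a product of spheres is in question. A finite group always has one, because it is allowed to permute the factors. A connected group cannot do this, and Oliver \cite{Oliver} proved that $SO(3)$ does not act freely on any product of spheres of equal dimension. This leaves the problem of deciding which compact Lie groups act freely when the dimensions are allowed to differ. To our knowledge no such action was known for $SU(n)$ with $n$ large. The fibre join arguments of \cite{AdemSmith, Klaus, UY} do not apply directly, since the obstruction groups they use are no longer finite. Theorem \ref{thm:intro1} settles the problem.

\begin{theorem}\label{thm:intro2}
Every compact Lie group acts freely and smoothly on a product of spheres. The least possible number of spheres is $n$ for $U(n)$ and $O(n)$, and it is $n-1$ for $SU(n)$ and $SO(n)$, where $n\geq 2$.
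\end{theorem}

Theorem \ref{thm:intro2} is proved in Section \ref{sect:Rank}. The lower bounds in it are known results, and the new part is the construction of the actions.

Our method resembles a construction of K\i zmaz and Yal\c c\i n \cite[Sec.~3]{KY}. They build an effective mod-$p$ spherical fibration for a finite group not involving $\mathrm{Qd}(p)$ in three moves. They choose a subgroup $Z$ that lies in all the subgroups which have to lose their fixed points, and whose normalizer $N$ controls fusion. They write down a linear $N$-sphere without $Z$-fixed points. Finally they carry this sphere over from $N$ to the whole group. Similar moves occur at each level of our tower. Here $Z$ is the largest remaining isotropy group. The ZJ-theorem used in \cite{KY} corresponds to the elementary fact that the most singular orbits are induced from $N$, and the comparison of $p$-completed classifying spaces corresponds to the Freudenthal suspension theorem.

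Two of our ingredients have a long history. The complexes in our tower have the orbit types of the regular $Sp(n)$-manifolds of Davis and Hsiang \cite{DavisHsiang}, and Lemma \ref{lem:thick} is a case of the equivariant thickening method of Edmonds--Lee \cite{EdmondsLee} and Pawa\l owski \cite{Pawalowski}.


\section{Spherical fibrations and normalizers}\label{sect:Fibrations}

Let $\Gamma=Sp(n)$ act on $\bV=\bH^n$. For $0\leq j\leq n$, let $Z_j\cong Sp(n-j)$ be the pointwise stabilizer of the subspace $\bH^j$ spanned by the first $j$ basis vectors. The pointwise stabilizer of any quaternionic subspace of dimension $j$ is conjugate to $Z_j$. The fixed space of $Z_j$ is $\bH^j$, and its normalizer is $N_j=Sp(j)\times Z_j$. We write $kU$ for the sum of $k$ copies of a representation or vector bundle $U$.

\begin{definition}
A finite $\Gamma$-CW-complex is \emph{$t$-regular} if each of its isotropy groups is conjugate to some $Z_j$ with $j\geq t$.
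\end{definition}

A point is $0$-regular, and an $n$-regular complex is free. Let $X$ be $t$-regular. The cells of type $\Gamma/Z_t$ form a subcomplex $\Sigma$. The fixed set $X^{Z_t}$ is a finite free complex for $N_t/Z_t=Sp(t)$, and
\begin{equation}\label{eq:induced}
\Sigma=\Gamma\times_{N_t}X^{Z_t}.
\end{equation}
If $H\leq\Gamma$ has a fixed point in $X$, then $\dim_{\bH}\bV^H\geq t$. In this case we denote by $U_H$ the representation of $H$ such that $U_H\oplus\bH^t\cong\bV$, where $H$ acts trivially on $\bH^t$.

We use the following standard facts.

\smallskip
(A) A compact smooth $H$-manifold is a finite $H$-CW-complex \cite{Illman}. By induction on cells, a finite $\Gamma$-CW-complex therefore has the $H$-homotopy type of a finite $H$-CW-complex for every $H\leq\Gamma$.

(B) Equivariant fibrations, taken up to fibre homotopy equivalence, can be built cell by cell. More precisely, the space of $\Gamma$-fibrations over a homotopy pushout is the homotopy pullback of the spaces of $\Gamma$-fibrations over the three pieces, and total spaces form the corresponding homotopy pushout. Fibrations over $\Gamma/H\times K$ with fibre an $H$-space $S$ are classified by $\Map(K,B\Aut_H(S))$, where $\Aut_H(S)$ is the monoid of $H$-self-equivalences of $S$. See \cite{Waner}, or combine Elmendorf's theorem \cite{Elmendorf} with descent for presheaves \cite[Sec.~6.1.3]{Lurie}.

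(C) Every vector bundle over a connected finite complex has a positive multiple whose sphere bundle is stably fibre homotopy trivial \cite{Atiyah}. The same then holds over any finite complex. A stably trivial spherical fibration is trivial if the dimension of the fibre is large compared with that of the base.
\smallskip

We first record the form of the suspension theorem that we need.

\begin{lemma}\label{lem:susp}
Let $S$ be the unit sphere of a real representation of $H$, and suppose that $\dim S^H\geq e\geq 2$. Then for every $c\geq 1$, the map
$$B\Aut_H(S)\to B\Aut_H(S*S^{c-1})$$
is an isomorphism on $\pi_i$ for $i\leq e-1$. Here $H$ acts trivially on $S^{c-1}$.
\end{lemma}

\begin{proof}
Choose a base point in $S^H$. Evaluation at this point is a fibration $\Map_H(S,S)\to S^H$ with $(e-1)$-connected base. So the spaces of free and of pointed $H$-self-maps of $S$ have the same homotopy groups in degrees at most $e-2$. The same is true for $S*S^{c-1}\simeq\Sigma^cS$.

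On pointed maps, suspension is the map
$$\Map^*_H(S,S)\to\Map^*_H(S,\Omega^c\Sigma^cS).$$
For $K\leq H$ put $d_K=\dim S^K\geq e$. On $K$-fixed points, $S\to\Omega^c\Sigma^cS$ is $(2d_K-1)$-connected by the Freudenthal theorem. A cell $H/K\times D^i$ of $S$ has $i\leq d_K$, so $2d_K-1-i\geq e-1$. By induction on cells, the displayed map is $(e-1)$-connected.

Suspension is thus a map of monoids which is bijective on $\pi_i$ for $i\leq e-2$. The result follows by passing to invertible components and taking classifying spaces.
\end{proof}

\begin{proposition}\label{pro:step}
Let $0\leq t<n$ and let $X$ be a $t$-regular complex. There are arbitrarily large integers $k$ for which there is a $\Gamma$-fibration $X'\to X$ with the following properties.
\begin{enumerate}
\item The fibre over a point of $X^H$ is $H$-homotopy equivalent to $S(kU_H)$.
\item The fibrewise join of $X'$ with $S^{4kt-1}$ is $\Gamma$-fibre homotopy equivalent to $X\times S(k\bV)$.
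\item $X'$ is $\Gamma$-homotopy equivalent to a $(t+1)$-regular complex.
\item Without the action, $X'$ is homotopy equivalent to $X\times S^{4k(n-t)-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $t=0$, we take $X'=X\times S(k\bV)$, which satisfies (1) and (2). Suppose that $t>0$. We begin over the subcomplex $\Sigma$. As a representation of the normalizer $N_t$, the space $\bV$ splits as $\bH^t\oplus\bH^{n-t}$. The subgroup $Z_t$ acts trivially on the first summand and fixes no nonzero vector of the second. By \eqref{eq:induced}, this induces a splitting of $\Gamma$-vector bundles
$$\Sigma\times\bV=\lambda\oplus\lambda^\perp.$$
The bundle $\lambda$ is pulled back from the bundle $X^{Z_t}\times_{Sp(t)}\bH^t$ over the finite complex $\Sigma/\Gamma$. By (C), there are arbitrarily large $k$ such that $S(k\lambda)$ is $\Gamma$-fibre homotopy equivalent to $\Sigma\times S^{4kt-1}$. For such $k$ we define $X'$ over $\Sigma$ to be $S(k\lambda^\perp)$. It satisfies (1), and we have an equivalence
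$$\theta: S(k\lambda^\perp)*S^{4kt-1}\simeq S(k\lambda^\perp)*S(k\lambda)=\Sigma\times S(k\bV).$$

Take $k$ so large that $i\leq 4k-2$ for every cell $\Gamma/H\times D^i$ of $X$. We extend the fibration and the equivalence $\theta$ together over the cells outside $\Sigma$. For such a cell we may take $H=Z_j$ with $j>t$, and then
$$\dim S(kU_H)^H=4k(j-t)-1\geq 4k-1.$$
Over the boundary of the cell, the fibration already constructed is classified by a map $S^{i-1}\to B\Aut_H(S(kU_H))$. The equivalence $\theta$ gives an extension over $D^i$ of its composite with
$$B\Aut_H(S(kU_H))\to B\Aut_H(S(k\bV)).$$
This last map is $i$-connected by Lemma \ref{lem:susp}. Hence the extension lifts, up to homotopy relative to $S^{i-1}$. By (B), the lift extends the fibration over the cell, and the homotopy extends $\theta$. After finitely many steps we obtain $X'\to X$ satisfying (1) and (2).

For every $t$, the total space $X'$ is built from finitely many pieces
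$$\big(\Gamma\times_{Z_j}S(kU_{Z_j})\big)\times D^i,\qquad j\geq t,$$
attached along their boundaries. The isotropy group of a vector of $kU_{Z_j}$ is the pointwise stabilizer of a subspace containing $\bH^j$. If $j=t$ and the vector is nonzero, this subspace is strictly larger than $\bH^t$. So each manifold $\Gamma\times_{Z_j}S(kU_{Z_j})$ is $(t+1)$-regular by (A), and (3) follows.

If we forget the action, then (2) says that $X'\to X$ is a stably trivial fibration with fibre $S^{4k(n-t)-1}$. For large $k$ it is trivial by (C). This proves (4).
\end{proof}

Starting from a point and applying Proposition \ref{pro:step} repeatedly, we obtain the tower.

\begin{proposition}\label{pro:tower}
There are integers $k_0,\dots,k_{n-1}>n$ and a sequence of $\Gamma$-maps
$$X_n\to X_{n-1}\to\dots\to X_0=\mathrm{pt}$$
such that $X_t$ is $t$-regular and $X_{t+1}\to X_t$ is equivalent to a fibration as in Proposition \ref{pro:step} with $k=k_t$. In particular
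$$X_t\simeq\prod_{s=0}^{t-1}S^{4k_s(n-s)-1}.$$
\end{proposition}

The next example shows why we work with spherical fibrations and not with vector bundles.

\begin{example}
Let $n\geq 2$ and $X_1=S(k_0\bV)$ with $k_0\geq 2$. Then
$$H^*_\Gamma(X_1;\bZ)=\bZ[q_1,\dots,q_n]/(q_n^{k_0}),$$
where the $q_i$ are the symplectic Pontryagin classes. The total class $(1+q_1+\dots+q_n)^k$ of $X_1\times k\bV$ contains the nonzero term $kq_{n-1}^{k-1}q_n$, of degree $4(k(n-1)+1)$. So for no $k\geq 1$ does this $\Gamma$-bundle split off a trivial summand $\bH^k$. By Proposition \ref{pro:step}, for suitable $k$ its sphere bundle does split off $S(\bH^k)$ as a join factor, up to fibre homotopy equivalence.
\end{example}


\section{The proof of Theorem \ref{thm:intro1}}\label{sect:Proof}

Fix a tower as in Proposition \ref{pro:tower} and an integer $f$ with $1\leq f<n$. Put
$$P=X_f^{Z_f},\qquad a_0=\sum_{t=0}^{f-1}k_t,\qquad p=\sum_{t=0}^{f-1}\big(4k_t(f-t)-1\big).$$
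The complex $P$ is a finite free $Sp(f)$-complex. Let $B=P/Sp(f)$. We denote by $\lambda$ and $\ad$ the vector bundles over $B$ associated with $\bH^f$ and with the adjoint representation, and we use the same symbols for their pullbacks.

We recall how the Spivak normal fibration $\nu$ behaves in fibrations (see \cite{Gottlieb, Klein}). In a fibration of connected homotopy finite spaces, the total space is a Poincar\'e complex if and only if the base and the fibre are, and then the formal dimensions add. The total space of a spherical fibration $\eta$ over a Poincar\'e complex $C$ has Spivak fibration $\nu_C-\eta$. The total space of a bundle over $C$ whose fibre is a closed smooth manifold and whose structure group is a compact Lie group has Spivak fibration $\nu_C-T_v$, where $T_v$ is the vertical tangent bundle.

\begin{lemma}\label{lem:spivak}
The complex $B$ is a simply connected Poincar\'e complex. Its dimension $b=p-\dim Sp(f)$ is divisible by $4$ and is at least $8$. Its Spivak fibration is the stable spherical fibration of $\ad-a_0\lambda$.
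\end{lemma}

\begin{proof}
Put $P_t=X_t^{Z_f}$ for $0\leq t\leq f$. By Proposition \ref{pro:step}, the $Sp(f)$-map $P_{t+1}\to P_t$ has homotopy fibre $S^{4k_t(f-t)-1}$, and its fibrewise join with $S^{4k_tt-1}$ is equivalent to $P_t\times S(k_t\bH^f)$. It follows that $P=P_f$ is simply connected, and hence so is $B$.

Let $\mathcal E$ be the Stiefel manifold of $f$-frames in $\bH^N$, where $N$ is so large that the connectivity of $\mathcal E$ exceeds the dimension of the complex $B$. Let $\mathcal G=\mathcal E/Sp(f)$ and $C=(\mathcal E\times P)/Sp(f)$. The map $C\to\mathcal G$ is a composite of spherical fibrations with stable classes $k_t\lambda$. So $C$ is a Poincar\'e complex of dimension $\dim\mathcal G+p$, and
$$\nu_C=-T\mathcal G-a_0\lambda.$$
On the other hand, $C\to B$ is a bundle with fibre $\mathcal E$ and vertical tangent bundle $T\mathcal G\oplus\ad$. Hence $B$ is a Poincar\'e complex of dimension $b$, and the pullback of $\nu_B$ to $C$ is
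$$\nu_C+T\mathcal G+\ad=\ad-a_0\lambda.$$
The bundle $C\to B$ has a section by the choice of $N$, so the same formula holds over $B$.

Finally $b=4\sum_t k_t(f-t)-2f(f+1)$. This is divisible by $4$, and it is at least $4k_0f-2f(f+1)\geq 8$ because $k_0>n>f$.
\end{proof}

We call two real $G$-vector bundles \emph{stably isomorphic} if they become isomorphic after adding product bundles $\bR^c$ and $\bR^{c'}$ with trivial action on the fibres. We identify a representation with the product bundle that it defines.

There may be a surgery obstruction to replacing $B$ by a manifold. The next lemma shows that it disappears when we restrict the action from $Sp(f)$ to $U(f)$. This is our reason for building the tower over the quaternions.

\begin{lemma}\label{lem:smooth}
There are arbitrarily large integers $a$ for which $P$ is $U(f)$-homotopy equivalent to a closed smooth free $U(f)$-manifold $L$ of dimension $p$ whose tangent bundle is stably isomorphic to $2a\,\bC^f$.
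\end{lemma}

\begin{proof}
By (C) and Lemma \ref{lem:spivak}, there are arbitrarily large $a$ such that $\xi=\ad-a\lambda$ is a vector bundle reduction of $\nu_B$. For such $a$ there is a degree one normal map $g:M\to B$, where $M$ is a closed smooth manifold with stable normal bundle $g^*\xi$. We refer to \cite{Browder} for this and for the other results of simply connected surgery used below. Let $\sigma\in L_b(\bZ)$ be the surgery obstruction of $g$.

We first concentrate the obstruction in a disc. By \cite[Thm 2.4]{Wall}, we may write $B=B_0\cup D^b$ where $(B_0,S^{b-1})$ is a Poincar\'e pair. By the plumbing theorem there is a degree one normal map
$$\kappa:(K,\partial K)\to(D^b,S^{b-1})$$
which is a homotopy equivalence on the boundary and has obstruction $\sigma$. The interior connected sum of $g$ and $-\kappa$ is a normal map to $(B_0,S^{b-1})$ with obstruction zero. Surgery relative to the boundary turns it into a homotopy equivalence. Gluing $K$ to its boundary, we get a new degree one normal map to $B$ with the same bundle $\xi$. So we may assume that $g$ is a homotopy equivalence of pairs over $(B_0,S^{b-1})$ and is equal to $\kappa$ over $D^b$.

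Now consider the bundle $E=P/U(f)\to B$ with fibre $\Phi=Sp(f)/U(f)$. Both $\Phi$ and $E$ are simply connected. Pulling back along $g$ gives a closed smooth manifold $M'$ and a degree one normal map $g':M'\to E$. The vertical tangent bundle of $E$ is $\ad-\ad'$, where $\ad'$ is the adjoint bundle of the principal $U(f)$-bundle $P\to E$. Hence $TM'$ is stably the pullback of $a\lambda-\ad'$.

The map $g'$ is a homotopy equivalence of pairs over $B_0$, and over $D^b$ it is $\kappa\times\mathrm{id}_\Phi$. By additivity, its obstruction is that of $\kappa\times\mathrm{id}_\Phi$. By the product formula \cite[Sec.~8]{Ranicki}, this is the product of $\sigma$ with the symmetric signature of $\Phi$ in $L^{f(f+1)}(\bZ)$. The group $L^{4i+2}(\bZ)$ is zero, and $L^{4i}(\bZ)$ is detected by the signature.

The manifold $\Phi$ is the complex Lagrangian Grassmannian. Its cohomology is spanned by Schubert classes, and its Poincar\'e polynomial is $\prod_{i=1}^f(1+u^{2i})$. By the Hodge index theorem, its signature is
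$$\sum_i(-1)^i\,b_{2i}(\Phi)=\prod_{i=1}^f\big(1+(-1)^i\big)=0,$$
where $b_{2i}$ denotes the Betti number. So the obstruction of $g'$ vanishes. We obtain a closed smooth manifold $\overline L$ and a homotopy equivalence $h:\overline L\to E$ such that $T\overline L$ is stably $h^*(a\lambda-\ad')$.

Let $L\to\overline L$ be the pullback of the principal bundle $P\to E$, with a smooth structure. Then $L\to P$ is a $U(f)$-homotopy equivalence and $\dim L=p$. The tangent bundle of $L$ is the pullback of $T\overline L\oplus h^*\ad'$, so it is stably isomorphic to $a\bH^f$. As a real representation of $U(f)$, this is $2a\,\bC^f$.
\end{proof}

\begin{lemma}\label{lem:thick}
Let $A$ be a closed smooth $G$-manifold, whose components may have different dimensions. Let $Y$ be obtained from $A$ by attaching finitely many free cells $G\times D^i$ with $i\leq d$. Let $R$ be a real representation of $G$, and let $\mu$ be a $G$-vector bundle over $A$ such that
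\begin{enumerate}
\item $G$ acts freely on $S(\mu)$, and $\mu$ has rank at least $d+3$ everywhere;
\item $TA\oplus\mu$ is stably isomorphic to $R$ and has constant rank $m+\dim G$, where $m\geq 2d+3$.
\end{enumerate}
Then $Y$ is $G$-homotopy equivalent to a compact smooth $G$-manifold $W$ of dimension $m+\dim G$ such that $G$ acts freely on $\partial W$, the bundle $TW$ is stably isomorphic to $R$, and the pair $(W,\partial W)$ is $(d+2)$-connected.
\end{lemma}

\begin{proof}
We use induction on the number of cells. If there are none, we take the disc bundle of $\mu$. Suppose that $W$ has been constructed, together with a stable isomorphism of $TW$ with $R$, and consider one more cell $G\times D^i$.

The attaching map of the cell is determined by a map $S^{i-1}\to W$. Since $(W,\partial W)$ is $(d+2)$-connected, we can deform this map into $\partial W$. The orbit space $\partial W/G$ is a manifold of dimension $m-1>2i$. So the projection of the map to $\partial W/G$ can be deformed to an embedding. Lifting the deformation, we obtain a $G$-embedding $G\times S^{i-1}\to\partial W$.

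Let $\omega$ be the normal bundle of $S^{i-1}$ in $\partial W/G$, and let $\mathfrak g$ be the Lie algebra of $G$. Along the lifted sphere we have
$$TW\cong\mathfrak g\oplus TD^i|_{S^{i-1}}\oplus\omega.$$
The stable isomorphism with $R$ therefore gives a stable framing of $\omega$. Since $\omega$ has rank $m-i>i$, this comes, up to homotopy, from a framing of $\omega$ itself. We use that framing to attach a handle $G\times D^i\times D^{m-i}$, and call the result $W'$. By the choice of framing, the stable isomorphism extends over $\{1\}\times D^i\times D^{m-i}$. It then extends equivariantly over the handle, because $G$ acts freely there. When $i=0$, we simply add a disjoint copy of $G\times D^m$.

The manifold $W'$ has the required $G$-homotopy type, and its boundary is free. Up to homotopy, $W'$ is obtained from $\partial W'$ by attaching the dual cell $G\times D^{m-i}$ and then gluing in $W$ along $\partial W$. Since $m-i\geq d+3$, the pair $(W',\partial W')$ is $(d+2)$-connected.
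\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro1}]
If $f=0$, we take the sphere $S(V)$. Assume that $f\geq 1$. Regard $U(n)$ as a subgroup of $\Gamma$, so that $\bV=V\otimes_{\bC}\bH$ and $\bV^g=V^g\otimes_{\bC}\bH$ for $g\in G$. Let $Y=X_f$. It is homotopy equivalent to the simply connected manifold
$$\Pi=\prod_{t=0}^{f-1}S^{4k_t(n-t)-1}.$$
Since $\Gamma$ is connected, $G$ acts trivially on the homology and cohomology of $Y$.

We first describe the singular set $Y^s=\{y\in Y\mid G_y\neq 1\}$. Let $\cA\subseteq\Gr_f(V)$ be the set of complex subspaces $F$ of dimension $f$ whose pointwise stabilizer $G_{(F)}$ in $G$ is nontrivial. For $F\in\cA$, every nontrivial element of $G_{(F)}$ has fixed space exactly $F$. Hence $G_{(F)}$ determines $F$, and it acts freely on $S(F^\perp)$. The groups $G_{(F)}$ are isotropy groups of the representation $fV$, so they fall into finitely many conjugacy classes. Thus $\cA$ is a finite union of $G$-orbits. In particular it is a closed submanifold of $\Gr_f(V)$.

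Suppose that $1\neq g\in G$ fixes $y\in Y$. The fixed space of $\Gamma_y$ in $\bV$ has dimension at least $f$ and lies in $\bV^g$. So it equals $\bV^g$, and $V^g\in\cA$. Conversely, if the fixed space of $\Gamma_y$ is $F\otimes_{\bC}\bH$ with $F\in\cA$, then $G_y=G_{(F)}\neq 1$. Together with \eqref{eq:induced}, this shows that
$$Y^s=\St(\cA)\times_{U(f)}P,$$
where $\St(\cA)$ is the manifold of orthonormal $f$-frames of $V$ that span a member of $\cA$.

By (A), $Y$ is $G$-homotopy equivalent to a finite $G$-CW-complex $Y'$. Equivariant maps and homotopies preserve singular sets, so $Y^s$ is $G$-homotopy equivalent to the singular subcomplex of $Y'$. Choose $d$ such that $i\leq d$ for all cells $G\times D^i$ of $Y'$. Note that $d$ is now fixed. Take a large $a$ and a manifold $L$ as in Lemma \ref{lem:smooth}, and put
$$A=\St(\cA)\times_{U(f)}L.$$
This is a closed smooth $G$-manifold which is $G$-homotopy equivalent to $Y^s$. So, up to $G$-homotopy equivalence, $Y$ is obtained from $A$ by attaching finitely many free cells $G\times D^i$ with $i\leq d$.

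Next we construct the bundle $\mu$. Let $A\times V=\gamma\oplus\gamma^\perp$ be the splitting pulled back from $\Gr_f(V)$. The bundle $A\to\cA$ gives $TA\cong T_v\oplus T\cA$. By Lemma \ref{lem:smooth}, $T_v$ is stably isomorphic to $2a\gamma$. The summand $T\cA$ is a real $G$-subbundle of $\operatorname{Hom}_{\bC}(\gamma,\gamma^\perp)$.

The isotropy group of a point of $A$ over $F$ is $G_{(F)}$, because $U(f)$ acts freely on $L$. It acts trivially on the fibre of $\gamma$. Hence $\gamma$ is pulled back from $A/G$, which is a finite union of closed manifolds of dimension at most $p$. It follows that the dual of $\gamma$ is a $G$-summand of $A\times\bC^{f+p}$. Therefore $T\cA$ embeds as a $G$-subbundle of $2a\gamma^\perp$ as soon as $2a\geq f+p$. Let $\mu$ be its orthogonal complement. Then
$$TA\oplus\mu\cong T_v\oplus 2a\gamma^\perp$$
is stably isomorphic to $2aV$ and has constant rank $p+4a(n-f)$. The group $G$ acts freely on $S(\mu)$, since $G_{(F)}$ acts freely on $S(F^\perp)$. The rank of $\mu$ is at least $4a(n-f)-\dim G$.

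For large $a$, Lemma \ref{lem:thick} now applies with $R=2aV$. It gives a compact $G$-manifold $W\simeq_G Y$ of dimension $p+4a(n-f)$ with a free action on $\partial W$. We also take $a$ so large that $\dim W\geq 2\dim\Pi+3$. It remains to identify $\partial W$, and for this we forget the action.

The manifold $W$ is stably parallelizable, and $W$ and $\partial W$ are simply connected. By general position there is an embedding $\Pi\to\operatorname{int}W$ which is a homotopy equivalence. Its normal bundle is stably trivial and has rank greater than $\dim\Pi$, so it is trivial. Let $\Pi\times D^{r+1}$ be a tubular neighbourhood, and let $W_1$ be the closure of its complement. Then $W_1$ and both of its boundary components are simply connected, and
$$H_*(W_1,\Pi\times S^r)\cong H_*(W,\Pi\times D^{r+1})=0.$$
By the $h$-cobordism theorem, $\partial W$ is diffeomorphic to $\Pi\times S^r$. This is a product of $f+1$ spheres.

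Finally, $G$ preserves the orientation of $W$, because $TW$ is stably isomorphic to a complex representation. Since $r>\dim\Pi$, we have $G$-isomorphisms $H_i(\partial W)\cong H_i(W)$ for $i\leq\dim\Pi$, and
$$H_i(\partial W)\cong H_{i+1}(W,\partial W)\cong H^{\dim W-i-1}(W)$$
for $i>\dim\Pi$. So $G$ acts trivially on $H_*(\partial W;\bZ)$.
\end{proof}


\section{The number of spheres and the rank}\label{sect:Rank}

Two lower bounds are known for the number of spheres. If a torus of rank $r$ acts freely on a product of $k$ spheres, then $r\leq k$ (see Allday and Halperin \cite{AlldayHalperin}). A recent preprint of VandeBogert \cite[Cor.~D]{VandeBogert} gives the same inequality for free actions of $(\bZ/2)^r$. We use the second result only for the lower bounds for $O(n)$ and $SO(n)$.

\begin{proof}[Proof of Theorem \ref{thm:intro2}]
Every compact Lie group embeds in some $U(n)$, so the first statement follows from Theorem \ref{thm:intro1}. The subgroups $U(n)$ and $O(n)$ of $U(n)$ have fixity $n-1$. An element of $SU(n)$ that fixes a hyperplane is trivial, so $SU(n)$ and $SO(n)$ have fixity $n-2$. Theorem \ref{thm:intro1} gives actions on the stated numbers of spheres.

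The groups $U(n)$ and $SU(n)$ contain tori of ranks $n$ and $n-1$. The groups $O(n)$ and $SO(n)$ contain $(\bZ/2)^n$ and $(\bZ/2)^{n-1}$. So these numbers cannot be lowered.
\end{proof}

The \emph{rank} of a finite group is the largest $r$ such that the group contains $(\bZ/\ell)^r$ for some prime $\ell$. This is the number of spheres that appears in the rank conjecture of Benson and Carlson \cite{BensonCarlson}. Theorem \ref{thm:intro1} attains it by a smooth action whenever the fixity is one less than the rank.

\begin{example}
A finite subgroup of $U(r)$ of rank $r$ acts freely and smoothly on a product of $r$ spheres, and so does a finite subgroup of $SU(r+1)$ of rank $r$. The first class contains the wreath products $\bZ/m\wr H$, where $m\geq 2$ and $H$ is any permutation group of degree $r$. In particular it contains all nontrivial Sylow subgroups of symmetric groups. It also contains the Weyl group of $E_8$, with $r=8$.
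\end{example}

There is also a consequence for noncompact groups.

\begin{corollary}
Let $\mathcal L$ be a Lie group with finitely many components. Then there is a product of spheres $M$ and an integer $d\geq 0$ such that $\mathcal L$ acts freely, properly, smoothly and cocompactly on $\bR^d\times M$. In particular every discrete subgroup of $\mathcal L$ acts freely and properly discontinuously on this manifold.
\end{corollary}

\begin{proof}
Let $K$ be a maximal compact subgroup of $\mathcal L$, so that $\mathcal L/K$ is diffeomorphic to some $\bR^d$. Let $K$ act freely and smoothly on a product of spheres $M$. The action of $\mathcal L$ on $\mathcal L\times_KM$ is free and proper, with orbit space $M/K$. This manifold is a smooth bundle over $\bR^d$ with fibre $M$, so it is diffeomorphic to $\bR^d\times M$.
\end{proof}

For the symplectic groups our result is sharp only up to homotopy. By Proposition \ref{pro:tower}, $Sp(n)$ acts freely on a finite complex homotopy equivalent to a product of $n$ spheres. The handle construction of Lemma \ref{lem:thick}, started from the empty manifold, turns this into a smooth free action on a product of $n+1$ spheres. The proof of Lemma \ref{lem:smooth} does not apply to $Sp(f)$ itself, and we do not know whether $Sp(n)$ acts freely and smoothly on a product of $n$ spheres for every $n$.


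\end{document}
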